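\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Gap}{\textsc{GapNorm}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\sig}{sig}

\title{How Many Adaptive Queries Break a Linear Sketch?}
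\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hardt and Woodruff showed that a linear sketch with $r$ rows cannot approximate
the Euclidean norm within a factor $B$ on $\mathrm{poly}(r,B)$ adaptively chosen
inputs. Cohen and Stemmer recently reduced the count to $O(r^2\log r)$ when the
relative error is a small constant. We determine the number of queries, up to
absolute constants, for every factor $B\ge2$ and every input dimension $n\ge2r$.
It is
\[
\Theta(B^2r^2)\quad\text{if }B\le\sqrt r,
\qquad\qquad
\Theta\big(r^3\log^3(2B/\sqrt r)\big)\quad\text{if }B\ge\sqrt r.
\]
With this many queries, an efficient attack makes a constant fraction of the
answers wrong, for any matrix and any estimator, including estimators with
memory and unbounded computation. Conversely, we construct a sketch that answers
a constant times this many adaptive queries with no error at all. In
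particular, the quadratic barrier is specific to constant approximation
factors, and sufficiently coarse sketches survive cubically many queries. At a
polylogarithmic cost, the attack works as soon as $n\ge r+1$.
\end{abstract}

\tableofcontents

\section{Introduction}

A linear sketch stores $Ax$ in place of $x\in\R^n$, where $A$ is a random
$r\times n$ matrix that is drawn once and then reused. Sketches of this kind are
standard in data streams, compressed sensing and distributed computation, and
their most basic use is to estimate $\|x\|_2$. If the inputs do not depend on
$A$, a Gaussian matrix gives constant-factor estimates for exponentially many
(in $r$) inputs.

\paragraph{Adaptively Chosen Inputs.}
This guarantee is lost when inputs depend on earlier answers. Hardt and
Woodruff~\cite{HW13} studied the promise problem $\Gap(B)$ of distinguishing
$\|x\|_2\le1$ from $\|x\|_2\ge B$. Their main theorem is an attack that sees only
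the answers and defeats any sketch with $r\le n-O(\log(nB))$ rows after
$\mathrm{poly}(r,B)$ queries. So every sketch has a finite lifetime, and one
would like to know how long it can be.

\paragraph{The Quadratic Barrier.}
Noisy estimators achieve a lifetime of $\widetilde\Omega(r^2)$
queries~\cite{HKMMS20,Bla23}. Cohen and Stemmer~\cite{CS26} proved that this is
optimal up to logarithmic factors when the relative error must be a small
constant. The theorem of~\cite{HW13}, however, concerns arbitrary approximation
factors. This leaves two questions. Must an attack pay polynomially in $B$? And
can a sketch get past $r^2$ queries by giving coarser answers?

\subsection{Our Results}

We answer both questions by finding the lifetime for every $B\ge2$. Put
\begin{equation}\label{eq:Q}
Q(r,B)=r^2\cdot\min\Big\{B^2,\ r\log^3\big(2+B^2/r\big)\Big\}.
\end{equation}
Up to constants, this is the quantity displayed in the abstract.

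\begin{theorem}[Informal version of Theorem~\ref{thm:attack}]
Let $n\ge2r$ and $B\ge2$. There is an attack that makes $O(Q(r,B))$ queries to
any linear sketch with $r$ rows and, with probability $9/10$, receives wrong
answers to $\Gap(B)$ on a constant fraction of them. If only $n\ge r+1$, the
same holds with $O(\min\{B^2r^2\log(2r),\,r^3\log^3B\})$ queries.
\end{theorem}

The estimator may know the attack and its whole history, and may change after
every query. The attack runs in time $\mathrm{poly}(r,\log B)$, so even
exponentially large approximation factors give no protection against
polynomial-time adversaries. The second theorem shows that the query bound
cannot be improved.

\begin{theorem}[Informal version of Theorem~\ref{thm:sketch}]
For all $n>r$ and $B\ge2$ there is a linear sketch with $r$ rows that, with
probability $9/10$, approximates the norm within a factor $B$ on every one of
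$\Omega(Q(r,B))$ adaptively chosen inputs.
\end{theorem}

This estimator sees nothing but the sketches, of which it remembers fewer than
$r$. For $n\le1000r$ it needs no memory at all (Theorem~\ref{thm:stateless}).
Hence in the range $2r\le n\le1000r$ our bound is also tight for the memoryless
randomized estimators considered in~\cite{HW13}.

\paragraph{Applications.}
Against a fixed estimator, the attack outputs a Gaussian distribution on which
the estimator errs with probability $1/3$ (Corollary~\ref{cor:cert}). This is
the form of conclusion in the main theorem of~\cite{HW13}. The logarithmic
dependence on $B$ also gives a nearly cubic attack for every norm.

\begin{corollary}[Informal]
For any norm on $\R^n$, no linear sketch with $r<n$ rows gives a
$B$-approximation on $O(r^3\log^3(rB))$ adaptively chosen inputs.
\end{corollary}

\subsection{Comparison to Previous Work}

With the parameters stated in~\cite{HW13}, the original attack has degree $14$
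in $r$ and a larger degree in $B$. Gribelyuk et al.~\cite{GLWYZ25} carried it
over to integer sketches and integer inputs. Ahmadian, Cohen and
Stemmer~\cite{ACS25} gave a nearly quadratic attack that either produces errors
or defeats the estimator that is optimal for its query distribution. That need
not be the estimator in use.

The closest work is that of Cohen and Stemmer~\cite{CS26}, whose model of an
informed responder we adopt. For $n>40r$ and a gap $1+\Theta(\alpha)$ with
$\alpha\le1$, they force errors with $O(r+\alpha^2r^2\log(2+\alpha^2r))$ queries.
They remove the logarithm for a restricted class of responders. In their regime
our Theorem~\ref{thm:attack} gives $O(r+\alpha^2r^2)$ against all responders.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llll}
\hline
 & gap & dimension & queries\\
\hline
attack~\cite{HW13} & $B\le\mathrm{poly}(n)$ & $n\ge r+O(\log(rB))$ & $\mathrm{poly}(r,B)$\\
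attack~\cite{CS26} & $1+{}$small constant & $n>40r$ & $O(r^2\log r)$\\
sketch~\cite{HKMMS20,Bla23} & constant & any & $\widetilde\Omega(r^2)$\\
\hline
attack, this paper & any $B\ge2$ & $n\ge2r$ & $O(Q(r,B))$\\
attack, this paper & any $B\ge2$ & $n\ge r+1$ & $O(Q(r,B)\log^3(2r))$\\
sketch, this paper & any $B\ge2$ & any & $\Omega(Q(r,B))$\\
\hline
\end{tabular}
\end{center}

Robust sketches for high accuracy were recently given in~\cite{CS26,GLL26}. The
robust streaming algorithms of~\cite{GLWYZ26,GLL26} draw fresh matrices during
the stream and so lie outside the present model. We know of no earlier fixed
sketch that provably survives $r^{2+\Omega(1)}$ arbitrary adaptive norm queries.

Our results have two limitations. Like~\cite{HW13,CS26}, we work with
real-valued inputs. Also, although for constant $B$ and $n\ge2r$ we use only
$O(r)$ rounds of adaptivity, our attack for large $B$ is fully sequential. It
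does not retain the $r$ rounds of~\cite{HW13}.

\subsection{Our Techniques and Proof Overview}

\paragraph{Attacking by minimizing regret.}
Join a Gaussian of small norm to a Gaussian of large norm by a path of
Gaussians. The expected answer of a correct estimator rises along the path, so
its gradient correlates with the direction of travel. The same gradient vanishes
in directions from $\ker A$, and one query estimates it without bias.
Correlation statements of this kind underlie~\cite{HW13,ACS25,CS26}. We feed the
estimates to an online learner that chooses the path. A path in a kernel
direction has zero expected loss, so a learner with small regret finds paths
whose endpoints the estimator confuses. Measuring progress against a hidden
comparator is also the approach of~\cite{CS26}, who apply matrix multiplicative
weights to the covariance.

For small $B$ we simply learn the mean, at cost $B^2r^2$. For large $B$ we learn
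the covariance by mirror descent with the log-determinant barrier, which makes
the dependence on $B$ logarithmic. We tie the mean to one column of the
covariance, and this is what replaces $\log B$ by $\log(2B/\sqrt r)$. Barrier
methods and Gaussian estimates of first and second derivatives are tools from
bandit optimization~\cite{AHR08,LG23,FHLM24}.

\paragraph{Protecting one block with another.}
Our sketch has three Gaussian blocks. The first gives a noisy estimate of the
distance from the query to a subspace $V$, initially $\{0\}$. The second audits
this estimate, and when the estimate is wrong, the query is added to $V$. For
constant noise, each answer leaks $O(1/r)$ bits about the first block and each
addition to $V$ takes $\Omega(r)$ bits. So $V$ stays small for about $r^3$
queries. The third block estimates the norm, with noise of order
$B\cdot\dist(x,V)$. We may as well give the attacker the restriction of this
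block to $V$, since a Gaussian matrix preserves all norms in a small subspace.
About the rest of the block, an answer leaks only $O(1/(B^2r))$ bits. So the
third block lasts for about $B^2r^2$ queries.

Several ingredients have precedents. Auditing with rare corrections is familiar
from private query release~\cite{HR10} and from the
estimator--corrector--learner framework of~\cite{GLWYZ26}. Controlling
adaptivity by mutual information follows~\cite{RZ16}, and the leave-one-out
bound is the method of Feldman and Steinke~\cite{FS18}. Dagan and
Kur~\cite{DK22} used bounded noise to remove logarithmic losses. Making one
secret learnable only near a low-dimensional set guarded by another secret is
inspired by the lower bound of Rajaraman and Han~\cite{RH26} for bandit convex
optimization, which also tracks Fisher information.

\subsection*{Paper Outline}
Section~\ref{sec:prelims} fixes the model. Section~\ref{sec:adv} reduces the
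attack to the construction of a potential, and Section~\ref{sec:attack} gives
two such constructions. Section~\ref{sec:info} proves the information bounds
that we use in Section~\ref{sec:sketch} to analyze the robust sketch.
Section~\ref{sec:apps} contains applications and extensions.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Notation.}
We write $\|\cdot\|$ and $\ip\cdot\cdot$ for the Euclidean norm and inner
product of vectors, and for the Frobenius norm and inner product of matrices.
The orthogonal projection onto $V$ is $P_V$. Logarithms are natural and all
implicit constants are absolute. A standard Gaussian matrix has independent
$N(0,1)$ entries. Relative entropy and mutual information are denoted by $\KL$
and $I(\cdot\,;\cdot)$.

\paragraph{Linear Sketches.}
A sketch consists of a matrix $A\in\R^{r\times n}$, fixed before the
interaction, and a \emph{responder}. An attacker submits queries
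$x_1,x_2,\dots$ and sees only the answers. In $\Gap(B)$ the answers are $\pm1$.
An answer is \emph{wrong} if it is $+1$ while $\|x\|\le1$, or $-1$ while
$\|x\|\ge B$. An estimate $z$ is a \emph{$B$-approximation} if
$\|x\|\le z<B\|x\|$, or if $x=0$ and $z=0$. Comparing such a $z$ with $B$ solves
$\Gap(B)$.

Our attacks allow an \emph{informed} responder~\cite{CS26}. It is randomized and
computationally unbounded. It knows $A$, the entire past of both parties, and
the distribution of the next query. The one restriction is that it observes the
randomness used to draw the current query $x$ only through $Ax$. Given the past,
its expected answer is therefore a measurable function $f\colon\R^n\to[-1,1]$
that depends only on $Ax$. We call $f$ the \emph{current rule}. The responders
that we construct use only the sketches $Ax_t$ and their own coins.

\paragraph{Distributions.}
We use the following standard results.

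\begin{fact}\label{fact:gauss}
\begin{enumerate}
\item If $x\sim N(\mu,I)$, then $\|x\|$ has variance at most $1$ (the Gaussian
Poincar\'e inequality).
\item \cite{DG03} If $v$ is a uniform unit vector in $\R^n$, $\Pi$ is an
orthogonal projection of rank $d<n$, and $0<a<1$, then
$\Pr\{\|\Pi v\|^2\le ad/n\}\le(ae^{1-a})^{d/2}$.
\item \cite{DS01} For $k\le m$, all singular values of a standard Gaussian
$m\times k$ matrix lie within $\sqrt k+t$ of $\sqrt m$, except with probability
$2e^{-t^2/2}$.
\item \cite{Gro75} If $P$ has density $\varphi$ with respect to $N(0,I)$ and
$\sqrt\varphi$ is Lipschitz, then
$\KL(P\,\|\,N(0,I))\le\frac12\E_P\|\nabla\log\varphi\|^2$.
\end{enumerate}
\end{fact}

The next fact is the data processing inequality for the indicator of an event.

\begin{fact}\label{fact:change}
If $P'(E)\le e^{-s}$, then $P(E)\le(\KL(P\|P')+\log2)/s$. In particular, if
$\Pr\{M\in E_y\}\le e^{-s}$ for every fixed $y$, then
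$\Pr\{M\in E_Y\}\le(I(M;Y)+\log2)/s$.
\end{fact}

\section{The Advantage Lemma}\label{sec:adv}

We first record how the expected answer varies with the query distribution.

\begin{lemma}\label{lem:grad}
Let $f\colon\R^n\to[-1,1]$ be measurable and depend only on $Ax$. For
$\Sigma\succ0$ put $F(\mu,\Sigma)=\E f(x)$, where $x=\mu+\Sigma^{1/2}g$ and
$g\sim N(0,I)$. Then $F$ is smooth, and
\[
\nabla_\mu F=\E\big[f(x)\,\Sigma^{-1/2}g\big],\qquad
\nabla_\Sigma F=\tfrac12\E\big[f(x)\,\Sigma^{-1/2}(gg^T-I)\Sigma^{-1/2}\big].
\]
Moreover, $\ip{\nabla_\mu F}{b}=\ip{\nabla_\Sigma F}{bb^T}=0$ for all
$b\in\ker A$.
\end{lemma}
\begin{proof}
Since $f$ is bounded, we may differentiate the Gaussian density under the
integral, which gives the formulas. For $t\ge0$, the law of $Ax$ is unchanged
when $\mu$ is replaced by $\mu+tb$ or $\Sigma$ by $\Sigma+tbb^T$. So $F$ is
constant along these rays.
\end{proof}

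Both of our attacks have the following form.

\begin{definition}[Testing attack]
A \emph{testing attack} has a scale $R>0$ and runs for $J$ rounds of equal
length. To ``query $x$'' it submits $x/R$, and we regard the current rule as a
function of $x$. At the start of round $j$ it fixes Gaussians $P_j^-,P_j^+$ with
\begin{equation}\label{eq:pair}
P_j^-\{\|x\|\le R\}\ge0.99,\qquad P_j^+\{\|x\|\ge BR\}\ge0.99.
\end{equation}
Each query of the round is drawn afresh from a mixture that gives weight $1/4$
to each of $P_j^-$ and $P_j^+$. The \emph{advantage} at a query with current
rule $f$ is $\frac12(\E_{P_j^+}f-\E_{P_j^-}f)$. We write $a_j\in[-1,1]$ for the
average advantage in round $j$, and $\E_j$ for expectation given everything
before that round.
\end{definition}

An informed responder knows the mixture, but it is not told which component
produced the current query. From now on $\delta=10^{-3}$.

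\begin{lemma}[Advantage]\label{lem:adv}
Consider a testing attack with $J\ge1/\delta$. Suppose there are random variables
$\Psi_j\ge0$, each determined before round $j$, such that
\begin{equation}\label{eq:pot}
\E\Psi_1\le\delta J/2\qquad\text{and}\qquad
\E_ja_j\le\delta/2+\Psi_j-\E_j\Psi_{j+1}\quad(1\le j\le J).
\end{equation}
Then $\E\sum_{j\le\sigma}a_j\le\delta J$ for every stopping time $\sigma\le J$.
Moreover, with probability at least $0.99$, at least a $\delta$ fraction of all
answers are wrong.
\end{lemma}
\begin{proof}
The event $\{j\le\sigma\}$ is determined before round $j$. Multiply the second
inequality of \eqref{eq:pot} by its indicator and sum over $j$. The sum
telescopes in expectation, which gives the first claim.

By \eqref{eq:pair}, a query with current rule $f$ and advantage $a$ is answered
wrongly with conditional probability at least
\[
\frac14\Big(\frac{1+\E_{P_j^-}f}2-0.01\Big)
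+\frac14\Big(\frac{1-\E_{P_j^+}f}2-0.01\Big)=\frac{0.98-a}4.
\]
Let $W_j$ be the fraction of wrong answers in round $j$. Let $\sigma$ be the
first round with $W_1+\dots+W_\sigma\ge\delta J$, or $J$ if there is none. Then
\[
2\delta J\ge\delta J+1\ge\E\sum_{j\le\sigma}W_j\ge\frac{0.98\,\E\sigma-\delta J}4.
\]
Hence $\E\sigma\le J/100$, and $\Pr\{\sigma=J\}\le0.01$ by Markov's inequality.
\end{proof}

\section{An Optimal Adaptive Attack}\label{sec:attack}

\begin{theorem}[Main]\label{thm:attack}
Let $n>r\ge1$ and $d=\min\{r,n-r\}$. There are attacks with the following costs
such that, for every $A\in\R^{r\times n}$ and every informed responder, with
probability at least $9/10$ at least a $10^{-3}$ fraction of the answers to
$\Gap(B)$ are wrong.
\begin{enumerate}
\item For $B>1$: $O\big((r+(B-1)^2r^2)\log(2r/d)\big)$ queries, made in
$O\big((1+(B-1)^2r)\log(2r/d)\big)$ rounds of non-adaptive queries.
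\item For $B\ge2$: $O\big(r^3\log^3(2+B^2/d)\big)$ queries.
\end{enumerate}
In particular, $O(Q(r,B))$ queries suffice when $n\ge2r$ and $B\ge2$.
\end{theorem}

All queries will be supported on the first $r+d$ coordinates, so we assume
$n=r+d\le2r$. For the analysis, let $\Pi$ be the orthogonal projection onto a
$d$-dimensional subspace of $\ker A$.

\subsection{Proof of Theorem~\ref{thm:attack}, part 1}

The attack is shown in Figure~\ref{fig:mean}. Correct answers shrink the matrix
$H_j$, while its component in the kernel only receives symmetric noise. The
second column of $H_j$ ensures that this component lives in dimension at least
two, even when $d=1$.

\begin{figure}[ht]
\fbox{\begin{minipage}{0.97\textwidth}
\textbf{Parameters:} $R=\sqrt{2n}+10$, \ $\rho=2((B-1)R+21)$, \
$\eta=\delta/(12n\rho)$, and
$J=\lceil12\rho^2(1+\log(n/d))/\delta^2\rceil$.

\smallskip
\textbf{Attack:} Let $H_1\in\R^{n\times2}$ be standard Gaussian.
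\textbf{For} $j=1$ \textbf{to} $J$:
\begin{enumerate}
\item Let $h$ be the longer column of $H_j$ and $v=h/\|h\|$. Put
$P_j^-=N(\sqrt n\,v,I)$ and $P_j^+=N((\sqrt n+\rho)v,I)$.
\item \textbf{For} $i=1$ \textbf{to} $n$, draw a standard Gaussian
$G_i\in\R^{n\times2}$ and make one query.
\begin{itemize}
\item With probability $1/4$ each, query a sample of $P_j^-$ or of $P_j^+$.
\item Otherwise query $wv+g$, where $w$ is uniform in
$[\sqrt n,\sqrt n+\rho]$ and $g\sim N(0,I)$. On answer $s$, overwrite with $sg$
the column of $G_i$ that is in the position of $h$.
\end{itemize}
\item Put $\Gamma=\sum_iG_i$ and
$H_{j+1}=H_j-\eta\,\dfrac{\|H_j\|^2}{\|h\|}\,\Gamma$.
\end{enumerate}
\end{minipage}}
\caption{The attack that learns a mean.}\label{fig:mean}
\end{figure}

We first check \eqref{eq:pair}. By Fact~\ref{fact:gauss}(1) and Chebyshev's
inequality, the norm of $wv+g$ lies in $[\sqrt{w^2+n}-11,\sqrt{w^2+n}+10]$ with
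probability at least $0.99$. For $w=\sqrt n$ the upper end is $R$. For
$w=\sqrt n+\rho$, convexity shows that the lower end is at least
$\sqrt{2n}+\rho/\sqrt2-11\ge BR$.

\begin{lemma}[Progress]\label{lem:progress1}
In every round,
\begin{align}
\E_j\log\|H_{j+1}\|^2&\le\log\|H_j\|^2-\frac{2\eta n}\rho\,\E_ja_j+12\eta^2n^2,
\label{eq:shrink}\\
\E_j\log\|\Pi H_{j+1}\|^2&\ge\log\|\Pi H_j\|^2.\label{eq:kernel}
\end{align}
\end{lemma}
\begin{proof}
Condition on everything before the $i$-th query of the round. Let $a$ be the
advantage at this query, and define $F$ from the current rule as in
Lemma~\ref{lem:grad}. Columns that are not overwritten have mean zero, so
\[
\E\ip{G_i}{H_j}
=\frac{\|h\|}{2\rho}\int_{\sqrt n}^{\sqrt n+\rho}\ip{\nabla_\mu F(wv,I)}{v}\rd w
=\frac{\|h\|\,a}{\rho}.
\]
Under the same conditioning $\E\|G_i\|^2=2n$. Also $\|\E G_i\|\le1$, because
$|\E\,s\ip gu|\le1$ for every unit vector $u$. Splitting $\Gamma$ into a
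martingale and the sum of the conditional means gives
$\E_j\|\Gamma\|^2\le2\cdot2n^2+2n^2=6n^2$. Since $\|H_j\|^2\le2\|h\|^2$,
\[
\frac{\|H_{j+1}\|^2}{\|H_j\|^2}
\le1-\frac{2\eta}{\|h\|}\ip{\Gamma}{H_j}+2\eta^2\|\Gamma\|^2.
\]
Now \eqref{eq:shrink} follows from $\log(1+t)\le t$.

The answer $s$ to $wv+g$ depends on $g$ only through $(I-\Pi)g$, and so it is
independent of $\Pi g$. Hence, given the past, $\Pi G_i$ is a standard Gaussian
element of the $2d$-dimensional space of matrices whose columns lie in the range
of $\Pi$. It follows that $\Pi H_{j+1}$ is $\Pi H_j$ plus a spherical Gaussian in
this space. The function $\log\|\cdot\|$ is subharmonic in dimension at least
two, and its mean value inequality gives \eqref{eq:kernel}.
\end{proof}

Put
\[
\Psi_j=\frac{\rho}{2\eta n}\log\frac{\|H_j\|^2}{\|\Pi H_j\|^2}\ge0.
\]
Since $6\eta n\rho=\delta/2$, Lemma~\ref{lem:progress1} gives the second
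condition in \eqref{eq:pot}. For the first, note that
$\rho/(2\eta n)=6\rho^2/\delta$ and
\[
\E\log\chi^2_{2n}-\E\log\chi^2_{2d}=\sum_{i=d}^{n-1}\frac1i\le1+\log(n/d).
\]
So Lemma~\ref{lem:adv} applies. The attack makes $nJ$ queries in $J$ rounds, and
$\rho^2=O(1+(B-1)^2r)$. This proves part 1. \qed

\subsection{Proof of Theorem~\ref{thm:attack}, part 2}

For positive definite $X,\Sigma$ and symmetric $G$, define
\[
D(X,\Sigma)=\tr(\Sigma^{-1}X)-\log\det(\Sigma^{-1}X)-n,\qquad
\|G\|_\Sigma=\|\Sigma^{1/2}G\Sigma^{1/2}\|.
\]
Here $D\ge0$ is the Bregman divergence of $-\log\det$. We need the usual
one-step inequality for mirror descent.

\begin{lemma}\label{lem:md}
Let $\cK$ be a compact convex set of positive definite matrices, let
$\Sigma,\Sigma^*\in\cK$, and suppose $\eta\|G\|_\Sigma\le1/2$. If $\Sigma'$
minimizes $\eta\ip GX+D(X,\Sigma)$ over $X\in\cK$, then
\[
\eta\ip{G}{\Sigma-\Sigma^*}\le D(\Sigma^*,\Sigma)-D(\Sigma^*,\Sigma')+\eta^2\|G\|_\Sigma^2.
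\]
\end{lemma}
\begin{proof}
First-order optimality of $\Sigma'$ gives
\[
\eta\ip G{\Sigma'-\Sigma^*}\le D(\Sigma^*,\Sigma)-D(\Sigma^*,\Sigma')-D(\Sigma',\Sigma).
\]
Put $M=\eta\Sigma^{1/2}G\Sigma^{1/2}$. Over all $X\succ0$, the function
$\eta\ip G{\Sigma-X}-D(X,\Sigma)$ is maximized at
$X=\Sigma^{1/2}(I+M)^{-1}\Sigma^{1/2}$, with value $\tr M-\log\det(I+M)$. This is
at most $\|M\|^2$, since $t-\log(1+t)\le t^2$ for $t\ge-1/2$. Take $X=\Sigma'$
and add the two inequalities.
\end{proof}

\begin{figure}[ht]
\fbox{\begin{minipage}{0.97\textwidth}
\textbf{Parameters:} $R=10\sqrt n$, \ $\gamma=2B$, \ $\Lambda=2+10^5\gamma^2/d$, \
$L=1+\log\Lambda$, \ $\eta=\delta/(6000n^2L^2)$, and
$J=\lceil2nL/(\eta\delta)\rceil$.

\smallskip
\textbf{Attack:} Draw a uniform unit vector $v$ and put
\[
\cK=\{\Sigma\succeq I:\ v^T\Sigma v=1+\gamma^2,\ \tr\Sigma\le n\Lambda\},\qquad
\Sigma_1=(1+\gamma^2)vv^T+\tfrac\Lambda2(I-vv^T).
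\]
\textbf{For} $j=1$ \textbf{to} $J$:
\begin{enumerate}
\item Write $\Sigma=\Sigma_j$, $S=\Sigma-I$ and $h=(R/\gamma)Sv$. Put
$P_j^-=N(0,I)$ and $P_j^+=N(h,\Sigma)$. For $\tau\in[0,1]$ let $C_\tau=I+\tau S$
and $\omega(\tau)=\tr(\Sigma C_\tau^{-1})$. Let
$\bar\omega=\int_0^1\omega(\tau)\rd\tau$.
\item Draw $g\sim N(0,I)$. Make one of the following four queries, chosen
uniformly, and call the answer $s$.
\begin{enumerate}
\item Query a sample of $P_j^-$. Set $G=0$.
\item Query a sample of $P_j^+$. Set $G=0$.
\item Draw $\tau$ with density $\omega/\bar\omega$ and query $C_\tau^{1/2}g$. Set
\[
G=\frac{2\bar\omega s}{\omega(\tau)}\,C_\tau^{-1/2}(gg^T-I)C_\tau^{-1/2}.
\]
\item Draw $w$ uniformly from $[0,1]$ and query $wh+\Sigma^{1/2}g$. Set
\[
G=\frac{2Rs}{\gamma}\big(\Sigma^{-1/2}gv^T+vg^T\Sigma^{-1/2}\big).
\]
\end{enumerate}
\item If $\eta\|G\|_\Sigma>1/2$, \emph{skip} the update and keep
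$\Sigma_{j+1}=\Sigma$. Otherwise let $\Sigma_{j+1}$ minimize
$\eta\ip GX+D(X,\Sigma)$ over $X\in\cK$.
\end{enumerate}
\end{minipage}}
\caption{The attack that learns a covariance. Queries (c) and (d) sample the two
legs of the path $N(0,I)\to N(0,\Sigma)\to N(h,\Sigma)$.}\label{fig:cov}
\end{figure}

The attack is shown in Figure~\ref{fig:cov}. We have $\Sigma_1\in\cK$ because
$\Lambda\ge2$ and $1+\gamma^2\le n\Lambda/2$. Condition \eqref{eq:pair} holds for
$P_j^-$ by Markov's inequality. It holds for $P_j^+$ because under this law
$\ip xv\sim N(2BR,1+4B^2)$, and $BR$ exceeds four standard deviations. By the
AM--GM inequality,
\begin{equation}\label{eq:det}
0\le\log\det\Sigma\le n\log\Lambda\qquad\text{for all }\Sigma\in\cK.
\end{equation}

By Fact~\ref{fact:gauss}(2), we have $\|\Pi v\|^2\ge10^{-5}d/n$ with probability
at least $0.99$. Fix such a $v$ and define
\[
b=\gamma\,\Pi v/\|\Pi v\|^2\in\ker A,\qquad\Sigma^*=I+bb^T.
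\]
Then $\ip bv=\gamma$ and $\|b\|^2\le10^5\gamma^2n/d$, so $\Sigma^*\in\cK$.
Moreover $\tr(\Sigma_1^{-1}\Sigma^*)\le1+2n$, and therefore by \eqref{eq:det}
\begin{equation}\label{eq:init}
D(\Sigma^*,\Sigma_1)\le1+n+n\log\Lambda\le2nL.
\end{equation}

\begin{lemma}\label{lem:est}
In every round, $\E_j\ip G{\Sigma-\Sigma^*}=2\E_ja_j$ and
$\E_j\|G\|_\Sigma^2\le3000n^2L^2$. The update is skipped with conditional
probability at most $\exp(-10^4nL)$.
\end{lemma}
\begin{proof}
Fix the current rule and define $F$ as in Lemma~\ref{lem:grad}. For every
symmetric matrix $U$, that lemma gives
\[
\E\ip GU=\int_0^1\ip{\nabla_\Sigma F(0,C_\tau)}{U}\rd\tau
+\int_0^1\Big\langle\nabla_\mu F(wh,\Sigma),\frac R\gamma\,Uv\Big\rangle\rd w.
\]
For $U=S$ the two integrals are $F(0,\Sigma)-F(0,I)$ and
$F(h,\Sigma)-F(0,\Sigma)$, and their sum is twice the advantage. For $U=bb^T$
both integrands vanish. Since $\Sigma-\Sigma^*=S-bb^T$, the first claim follows.

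Let $s_i\ge0$ be the eigenvalues of $S$, and read $\log(1+s_i)/s_i$ as $1$ when
$s_i=0$. Then
\[
\bar\omega=\sum_i(1+s_i)\frac{\log(1+s_i)}{s_i}\le n+\log\det\Sigma\le nL.
\]
In case (c), put $W=\Sigma C_\tau^{-1}$. The two factors commute, so $W\succ0$ and
\[
\|G\|_\Sigma=\frac{2\bar\omega}{\tr W}\big\|W^{1/2}(gg^T-I)W^{1/2}\big\|
\le2nL\Big(1+\frac{g^TWg}{\tr W}\Big).
\]
In case (d), using $\gamma\ge4$,
\[
\|G\|_\Sigma\le\frac{4R}\gamma\sqrt{1+\gamma^2}\,\|g\|\le44\sqrt n\,\|g\|
\le22n\Big(1+\frac{\|g\|^2}n\Big).
\]
So in all cases $\|G\|_\Sigma\le22nL(1+Y)$, where, given the case and $\tau$, the
variable $Y$ is a convex combination of squares of standard Gaussians. Jensen's
inequality gives $\E(1+Y)^2\le6$ and $\E e^{Y/4}\le\sqrt2$. The former proves the
second claim. A skip requires $1+Y>1/(44\eta nL)>10^5nL$, so the latter proves
the third.
\end{proof}

We can now conclude. Since $\Sigma\succeq I$,
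\[
|\ip G{\Sigma-\Sigma^*}|\le\|G\|_\Sigma\,\big\|I-\Sigma^{-1/2}\Sigma^*\Sigma^{-1/2}\big\|
\le2n\Lambda\|G\|_\Sigma.
\]
By Cauchy--Schwarz, Lemma~\ref{lem:est} and $\Lambda\le e^L$, a skipped update
contributes at most $110n^2Le^{L-5000nL}\le\delta/4$ to
$\E_j\ip G{\Sigma-\Sigma^*}$. When the update is not skipped we apply
Lemma~\ref{lem:md}. Altogether,
\begin{equation}\label{eq:step}
2\E_ja_j\le\frac{D(\Sigma^*,\Sigma_j)-\E_jD(\Sigma^*,\Sigma_{j+1})}\eta
+\frac\delta2+\frac\delta4.
\end{equation}
By \eqref{eq:init} and \eqref{eq:step}, the potential
$\Psi_j=D(\Sigma^*,\Sigma_j)/(2\eta)$ satisfies \eqref{eq:pot}. Taking the choice
of $v$ into account, Lemma~\ref{lem:adv} gives success probability at least
$0.98$. The number of queries is $J=O(n^3L^3)$, and $L=O(\log(2+B^2/d))$. This
completes the proof of Theorem~\ref{thm:attack}. \qed

\begin{remark}[Running time]
We count real arithmetic and sampling at unit cost. The first attack takes
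$O(r)$ operations per query. In the second, the update minimizes an
$(n\Lambda)^{-2}$-strongly convex function over $\cK$, and it need not be exact.
Indeed, $D(\Sigma^*,\cdot)$ is $2n\Lambda$-Lipschitz on $\cK$. So a feasible point
within $\eta\delta/(8n\Lambda)$ of the minimizer adds at most $\delta/4$ to
\eqref{eq:step}, and \eqref{eq:pot} still holds. The ellipsoid method finds such
a point in time $\mathrm{poly}(r,\log B)$.
\end{remark}

\section{What Noisy Answers Reveal about a Gaussian Matrix}\label{sec:info}

Throughout this section $m$ is at least a large constant, $n\ge m$,
$k=\lfloor m/100\rfloor$, and $M$ is a standard Gaussian $m\times n$ matrix. An
\emph{analyst} interacts with $M$. It may use randomness independent of $M$. We
condition on that randomness and treat the analyst as deterministic.

All additive noise is drawn afresh from the density
\[
p(u)=\tfrac{15}{16}(1-u^2)^2\quad\text{for }|u|\le1,\qquad p(u)=0\quad\text{otherwise}.
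\]
The function $\sqrt p$ is bounded and $2$-Lipschitz. For $\xi\sim p$, the score
$p'(\xi)/p(\xi)$ has mean $0$ and variance $10$. We write
$\sig(u)=1/(1+e^{-u})$. For a subspace $V$ and $x\notin V$, put
\[
\theta(x,V)=\log\dist(x,V),\qquad
\theta_M(x,V)=\log\frac{\dist(Mx,MV)}{\sqrt m}.
\]
If $Mx\in MV$ we set $\theta_M(x,V)=0$. This case will have probability zero.

\begin{lemma}\label{lem:tail}
There is a constant $c_0>0$ with the following property. Let $\ell\ge1/10$. Fix
linearly independent $x_1,\dots,x_j$ with $j\le k$, and let
$V_i=\spn(x_1,\dots,x_{i-1})$. Then the events
$|\theta_M(x_i,V_i)-\theta(x_i,V_i)|\ge\ell$ are independent, and each has
probability at most $e^{-c_0m\ell}$.
\end{lemma}
\begin{proof}
Let $u_1,\dots,u_j$ be the Gram--Schmidt basis. The ratio
$\dist(Mx_i,MV_i)/\dist(x_i,V_i)$ is the distance from $Mu_i$ to the span of
$Mu_1,\dots,Mu_{i-1}$. Given these earlier vectors, its square is $\chi^2_\nu$
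with $\nu=m-i+1\ge0.99m$. This proves independence. The $i$-th event implies
$|\log(\chi_\nu^2/\nu)|\ge2\ell-\log(m/\nu)\ge\ell$. By the Chernoff bound the two
tails are at most $\exp(-\frac\nu2(e^{\pm\ell}-1\mp\ell))$, and
$e^{\pm\ell}-1\mp\ell\ge\ell/25$ for $\ell\ge1/10$.
\end{proof}

\subsection{Noisy distances}

\begin{lemma}\label{lem:leak}
Suppose that in each of $T$ steps the analyst either passes, or adaptively
chooses $V$ with $\dim V<k$ and $x\notin V$ and receives an answer $Y_t$ of one
of the two kinds below. Let $Y=(Y_1,\dots,Y_T)$.
\begin{enumerate}
\item If all answers are $Y_t=\theta_M(x,V)+\ell\xi_t$ with $\xi_t\sim p$ and a
fixed $\ell\ge1/10$, then $I(M;Y)=O(T/(m\ell^2))$.
\item Suppose all answers are bits, equal to $1$ with probability
$\sig(\phi_t(\theta_M(x,V)))$. Here $\phi_t$ is a $\mu$-Lipschitz function chosen
by the analyst, and $\mu\le m/8$. If the analyst stops after receiving $k$ ones,
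then $I(M;Y)=O(\mu^2)$.
\end{enumerate}
In both cases, almost surely $M$ is injective on every $V+\R x$ that occurs.
\end{lemma}
\begin{proof}
Let $M^-$ be $M$ without its first row, and define $\theta_{M^-}$ with the same
normalization $\sqrt m$. Given $M$, the transcript $Y$ has a density with respect
to a fixed $\sigma$-finite measure. So an event that has probability zero over
$M$ for each fixed transcript has probability zero in the interaction. In
particular, $M$ and $M^-$ are almost surely injective on each $V+\R x$.

\emph{Leaving out one row.} The rows $M_i$ are independent and play symmetric
roles. Hence, as in~\cite{FS18},
\[
I(M;Y)=\sum_iI(M_i;Y\mid M_{<i})\le\sum_iI(M_i;Y\mid M_{\ne i})
=m\,I(M_1;Y\mid M^-).
\]
The last mutual information is at most the expected relative entropy from the
law of $Y$ given $M$ to any law that depends only on $M^-$. By the chain rule,
\begin{equation}\label{eq:loo}
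I(M;Y)\le m\sum_t\E\,\KL(W_t\,\|\,W_t').
\end{equation}
Here $W_t$ is the law of $Y_t$ given $(M,Y_{<t})$, and $W_t'$ is any law
determined by $(M^-,Y_{<t})$. Steps at which the analyst passes contribute
nothing.

\emph{The effect of one row.} Consider step $t$. Let $j=\dim V$ and
$\Delta=\theta_M(x,V)-\theta_{M^-}(x,V)$. We claim that, given $(M^TM,Y_{<t})$,
\begin{equation}\label{eq:Delta}
\Delta\sim\tfrac12\log(1+Z/Z'),\qquad
Z\sim\chi^2_1,\quad Z'\sim\chi^2_{m-j-1}\ \text{ independent}.
\end{equation}
Let the columns of $X$ be a basis of $V$ followed by $x$. Let
$U_1,\dots,U_{j+1}$ be the Gram--Schmidt basis of the columns of $MX$. Then
$e^{-\Delta}$ is the distance from $U_{j+1}$ to $\spn(U_1,\dots,U_j,e_1)$, so
$\Delta$ is a function of the frame $U$. The answers depend on $M$ only through
$M^TM$. Therefore $(OM,Y_{<t})$ has the same law as $(M,Y_{<t})$ for every
orthogonal $O$, and $U$ is a uniformly random frame given $(M^TM,Y_{<t})$. We may
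thus compute the law of $\Delta$ as if $MX$ were standard Gaussian. In that case
$e^{2\Delta}$ is the ratio of the squared projections of the last column onto
nested subspaces of dimensions $m-j$ and $m-j-1$, both independent of that
column. This proves \eqref{eq:Delta}.

From $0\le\Delta\le Z/(2Z')$ we get $\E\Delta^i=O(m^{-i})$ for $1\le i\le6$. Put
$\nu=(m-j-1)/2\ge0.49m$. Since $e^{-2\Delta}\sim\mathrm{Beta}(\nu,1/2)$, we also get
\[
\E e^{m\Delta/4}
=\frac{\Gamma(\nu-m/8)\,\Gamma(\nu+1/2)}{\Gamma(\nu-m/8+1/2)\,\Gamma(\nu)}=O(1).
\]

\emph{Part 1.} Distinct shifts of $p$ have different supports, so we compare with
a density that has heavier tails. Let $\eps=(m\ell)^{-2}$, let
$\psi(u)=1/(\pi(1+u^2))$, and put $q=(1-\eps)p+\eps\psi$. Take $W_t'$ to be the
law of $\theta_{M^-}(x,V)+\ell\zeta$ with $\zeta\sim q$. Write $a=\Delta/\ell$ and
$p_a=p(\cdot-a)$. Bounding relative entropy by the $\chi^2$-divergence,
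\[
\KL(W_t\|W_t')=\KL(p_a\|q)\le2\int\frac{(p_a-p)^2}q+2\int\frac{(p-q)^2}q.
\]
We have $q\ge p/2$ and $q\ge\eps\psi$. So the second integral is at most
$\eps^2\int(p^2+\psi^2)/q\le2\eps$. Since $\sqrt p$ is $2$-Lipschitz,
$(p_a-p)^2\le32a^2(p+a^2)$. The function $p_a-p$ is supported on a set of measure
at most $4$, on which $1/\psi=O(1+a^2)$. Therefore
\[
\KL(W_t\|W_t')=O\big(\eps+a^2+(a^4+a^6)/\eps\big).
\]
This has expectation $O(\eps)$, and part 1 follows from \eqref{eq:loo}.

\emph{Part 2.} Let $u=\phi_t(\theta_M(x,V))$ and $u'=\phi_t(\theta_{M^-}(x,V))$,
so that $|u-u'|\le\mu\Delta$. Take $W_t'$ to be Bernoulli with mean $\sig(u')$.
As a function of $u'$, the relative entropy and its derivative vanish at $u$, and
its second derivative is $\sig'(u')\le\sig(u')\le e^{|u-u'|}\sig(u)$. Hence
\[
\KL(W_t\|W_t')\le\tfrac12\sig(u)\,\mu^2\Delta^2e^{\mu\Delta}.
\]
The factor $\sig(u)$ is determined by $(M^TM,Y_{<t})$. By \eqref{eq:Delta} and
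Cauchy--Schwarz, the expectation is $O(\mu^2/m^2)\cdot\Pr\{Y_t=1\}$. Since
$\sum_t\Pr\{Y_t=1\}\le k\le m$, part 2 follows from \eqref{eq:loo}.
\end{proof}

\subsection{Noisy norms near a known subspace}

In the next game the analyst knows $M$ exactly on a subspace $V$, initially
$\{0\}$. Fix $\kappa>0$. There are two kinds of moves.
\begin{itemize}
\item \emph{Reveal.} Choose a unit vector $u\perp V$, receive $Mu$, and replace
$V$ by $V+\R u$.
\item \emph{Probe.} Choose $x$ and $\beta\ge\kappa\dist(x,V)$, and receive
$w=\|Mx\|/\sqrt m+\beta\xi$ with $\xi\sim p$.
\end{itemize}
A probe is \emph{bad} if $\big|w-\|x\|\big|>\|x\|/2+\beta$. The noise may be far
smaller than $\|x\|$, so the mutual information between $M$ and the answers is
not bounded. We show instead that the revealed vectors remain nearly Gaussian.

\begin{lemma}\label{lem:tube}
An analyst who makes at most $T$ probes and at most $k-1$ reveals, in any
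adaptive order, obtains a bad probe with probability $O(T/(\kappa^2m^2)+1/m)$.
\end{lemma}
\begin{proof}
The analyst can recognize a bad probe. Modify it so that it stops probing at the
first bad probe $x$ and, if $x\notin V$, reveals the direction of $P_{V^\perp}x$.
In every case, let it finish with arbitrary further reveals until it has made
exactly $k$. Let $u_1,\dots,u_k$ be the revealed directions, and put
$N=(Mu_1,\dots,Mu_k)$. Since $|\xi|\le1$, a bad probe implies that $N$ has a
singular value outside $[\frac12\sqrt m,\frac32\sqrt m]$. For a standard Gaussian
matrix this has probability at most $e^{-m/20}$, by Fact~\ref{fact:gauss}(3). By
Fact~\ref{fact:change}, it suffices to show that
\begin{equation}\label{eq:goal}
\KL\big(\mathrm{law}(N)\,\|\,\text{standard Gaussian}\big)\le\frac{5T}{\kappa^2m}.
\end{equation}

The answer to a probe with $x\in V$ is independent of $M$ given the history, so
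we ignore such probes. At any time, the remaining probes $(x_s,\beta_s,w_s)$ made
so far define the likelihood
\[
\mathcal L(X)=\prod_sp\Big(\frac{w_s-\|Xx_s\|/\sqrt m}{\beta_s}\Big),
\qquad X\in\R^{m\times n}.
\]
Given the history, $MP_V$ is known, and $MP_{V^\perp}$ has density proportional to
$\mathcal L(M)$ with respect to its original Gaussian law. This follows by
induction on the moves. A probe multiplies the density by one factor, by Bayes'
rule. A reveal conditions on one factor of a Gaussian product measure.

Let $Z=\nabla\log\mathcal L(M)$, evaluated at the true matrix. We follow the
quantity $\|ZP_{V^\perp}\|^2$, which starts at zero. For a probe with $x\notin V$
we have $Mx\ne0$ almost surely, and the probe adds to $Z$ the matrix
\[
-\frac{p'(\xi)}{p(\xi)}\cdot\frac{(Mx)\,x^T}{\beta\sqrt m\,\|Mx\|}.
\]
Given $M$ and the history, this increment has mean zero. So the probe raises the
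expectation of $\|ZP_{V^\perp}\|^2$ by
$10\dist(x,V)^2/(\beta^2m)\le10/(\kappa^2m)$. Revealing $u$ lowers
$\|ZP_{V^\perp}\|^2$ by exactly $\|Zu\|^2$. The quantity is never negative. Hence,
writing $Z_i$ for the value of $Z$ at the $i$-th reveal,
\begin{equation}\label{eq:energy}
\sum_{i=1}^k\E\|Z_iu_i\|^2\le\frac{10T}{\kappa^2m}.
\end{equation}

Let $\mathcal H_i$ consist of the history before the $i$-th reveal together with
the restriction of $M$ to $(V+\R u_i)^\perp$. Given $\mathcal H_i$, the vector
$Mu_i$ has density proportional to $\mathcal L(M)$ with respect to $N(0,I_m)$, and
the gradient of the log-density is $Z_iu_i$. The function $\sqrt{\mathcal L}$ is
a finite product of bounded Lipschitz functions. So Fact~\ref{fact:gauss}(4)
gives
\[
\E\,\KL\big(\mathrm{law}(Mu_i\mid\mathcal H_i)\,\|\,N(0,I_m)\big)
\le\tfrac12\E\|Z_iu_i\|^2.
\]
The vectors $Mu_1,\dots,Mu_{i-1}$ are determined by $\mathcal H_i$. By convexity
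of relative entropy, the same bound holds when we condition on these vectors
alone. The chain rule and \eqref{eq:energy} now give \eqref{eq:goal}.
\end{proof}

\section{A Matching Robust Sketch}\label{sec:sketch}

\begin{theorem}\label{thm:sketch}
There are constants $c,r_0>0$ such that the following holds for all
$n>r\ge r_0$ and $B\ge2$. Let $A\in\R^{r\times n}$ be standard Gaussian. There is
a responder, which sees only the sketches of the queries, such that against
every attacker making at most $c\,Q(r,B)$ queries, with probability at least
$9/10$ all answers are $B$-approximations.
\end{theorem}

Let $m=\lfloor r/3\rfloor$ and $k=\lfloor m/100\rfloor$. Let $A_1,A_2,A_3$ be
disjoint blocks of $m$ rows of $A$. Figure~\ref{fig:sketch} gives the responder
for $B\ge B_0=7e^{13}$. The simpler case $B<B_0$ is treated at the end.

\begin{figure}[ht]
\fbox{\begin{minipage}{0.97\textwidth}
\textbf{Parameters:} For a small constant $c_1\in(0,1)$,
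\[
\ell=\max\Big\{1,\frac1{13}\log\frac B{7\sqrt m}\Big\},\qquad
\kappa=\frac B{7e^{12\ell}},\qquad
T=\big\lfloor c_1\min\{\kappa^2m^2,\,m^3\ell^3\}\big\rfloor,
\]
and $\lambda=\log(100T)$.

\smallskip
\textbf{State:} A subspace $V$, initially $\{0\}$. It is spanned by earlier
queries and represented by their sketches.

\smallskip
\textbf{On query} $x$:
\begin{enumerate}
\item If $x\in V$, set $\beta=0$ and go to step 4.
\item Put $y=\theta_{A_1}(x,V)+\ell\xi$ with $\xi\sim p$.
\item Raise an \emph{alarm} with probability
$\sig\big(\lambda(|y-\theta_{A_2}(x,V)|/\ell-4)\big)$.
\begin{itemize}
\item On an alarm, replace $V$ by $V+\R x$ and set $\beta=0$. If now
$\dim V=k$, give up.
\item Otherwise set $\beta=\kappa e^{y+6\ell}$.
\end{itemize}
\item Put $w=\|A_3x\|/\sqrt m+\beta\xi'$ with $\xi'\sim p$, and \textbf{output}
$z=2(w+\beta)$.
\end{enumerate}
\end{minipage}}
\caption{The robust responder. The test in step 1 is implemented as
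$A_1x\in A_1V$.}\label{fig:sketch}
\end{figure}

\subsection{Proof of Theorem~\ref{thm:sketch}}

Assume $B\ge B_0$ and consider $T$ queries. We study one block at a time. The
attacker, the other two blocks and their noise then form an analyst in the sense
of Section~\ref{sec:info}. This analyst knows the queries, and hence it knows
$V$. We analyze the process with the exact test $x\in V$. By the last assertion
of Lemma~\ref{lem:leak}, this test almost surely agrees with $A_1x\in A_1V$ at all
times. So the responder can be run from the sketches alone.

For a query that reaches step 2, abbreviate $\theta=\theta(x,V)$ and
$\theta_i=\theta_{A_i}(x,V)$, with $V$ taken before any update. Say that
\emph{the audit fails} if there is an alarm although $|y-\theta|<2\ell$, or there
is no alarm although $|y-\theta|>6\ell$.

\begin{claim}\label{claim:audit}
The probability that some audit fails is at most $0.01+O((\log m)^2/m)$.
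\end{claim}
\begin{proof}
Call the coin in step 3 unlucky if it raises an alarm when $|y-\theta_2|\le3\ell$,
or raises none when $|y-\theta_2|\ge5\ell$. Some coin is unlucky with probability
at most $Te^{-\lambda}=0.01$. If an audit fails and its coin is not unlucky, then
$|\theta_2-\theta|>\ell$.

The block $A_2$ affects the process only through the sequence $Y$ of alarm bits.
We apply Lemma~\ref{lem:leak}(2) with $\mu=\lambda/\ell$, which is $O(\log m)$
because $T\le m^3\ell^3$. It gives $I(A_2;Y)=O(\log^2m)$. Given the analyst's
randomness, $Y$ determines the first failed audit and its pair $(x,V)$. For a
fixed pair, Lemma~\ref{lem:tail} bounds the probability of
$|\theta_2-\theta|>\ell$ by $e^{-c_0m}$. Fact~\ref{fact:change} completes the
proof.
\end{proof}

\begin{claim}\label{claim:capacity}
The probability that the responder gives up while no audit has failed is
$O(c_1+1/m^2)$.
\end{claim}
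\begin{proof}
On this event there are $k$ alarms. Each has $|y-\theta|\ge2\ell$, and so
$|\theta_1-\theta|\ge\ell$. The block $A_1$ affects the process only through the
sequence $Y$ of values $y$, and $I(A_1;Y)=O(T/(m\ell^2))$ by
Lemma~\ref{lem:leak}(1). Given the analyst's randomness, $Y$ determines the
queries that raised alarms. For fixed such queries, all $k$ deviations occur with
probability at most $e^{-c_0km\ell}$, by Lemma~\ref{lem:tail}.
Fact~\ref{fact:change} gives the bound $O(T/(m^3\ell^3)+1/m^2)$.
\end{proof}

\begin{claim}\label{claim:correct}
The probability that some answer is not a $B$-approximation, at a time when no
audit has failed and the responder has not given up, is $O(c_1+1/m)$.
\end{claim}
\begin{proof}
Stop the process as soon as an audit fails or the responder gives up. Until
then, whenever step 4 is reached,
\begin{equation}\label{eq:beta}
\kappa\dist(x,V)\le\beta\le\kappa e^{12\ell}\|x\|=B\|x\|/7.
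\end{equation}
Indeed, either $x\in V$ and $\beta=0$, or else $|y-\theta|\le6\ell$. The process
can therefore be simulated by an analyst in the game of Lemma~\ref{lem:tube} with
$M=A_3$. It makes a reveal at each alarm and a probe at each step 4. Except with
probability $O(c_1+1/m)$ no probe is bad, and then
\[
\|x\|\le z\le3\|x\|+4\beta\le(3+4B/7)\|x\|.
\]
Since $B>7$, this is a $B$-approximation.
\end{proof}

For small $c_1$ and large $r_0$, the three probabilities sum to less than $1/10$.
We next check that $T=\Omega(Q(r,B))$. If $\ell=1$, then
$\kappa=B/(7e^{12})\le e\sqrt m$, so $T=\Omega(\kappa^2m^2)=\Omega(B^2r^2)$. If
$\ell>1$, then $B=7\sqrt m\,e^{13\ell}$ and $\kappa^2m^2=m^3e^{2\ell}\ge m^3\ell^3$.
So $T=\Omega(r^3\ell^3)$, while $\log(2+B^2/r)=O(\ell)$.

Finally let $2\le B<B_0$, so that $Q(r,B)=O(r^2)$. Answer $0$ if $A_1x=0$.
Otherwise put $y=\theta_{A_1}(x,\{0\})+\xi/10$ and answer $e^{y+1/5}$. This is a
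$2$-approximation unless $\big|y-\log\|x\|\big|>1/5$. The first query at which
that happens is determined by the transcript, and it satisfies
$\big|\theta_{A_1}(x,\{0\})-\log\|x\|\big|>1/10$. By Lemma~\ref{lem:tail},
Lemma~\ref{lem:leak}(1) and Fact~\ref{fact:change}, such a query occurs among the
first $T$ with probability $O(T/m^2+1/m)$. This is below $1/10$ when $T$ is a
small constant times $r^2$. \qed

\section{Applications and Extensions}\label{sec:apps}

\subsection{Responders without memory}

When $n=O(r)$, the block $A_1$ cannot overestimate a norm by much. The subspace
$V$ can then be moved from the responder into the analysis.

\begin{theorem}\label{thm:stateless}
If $n\le1000r$, then Theorem~\ref{thm:sketch} holds with a responder that applies
one fixed randomized function to $Ax$ and keeps no state.
\end{theorem}
\begin{proof}
For $B<B_0$ the responder above already has this form. For $B\ge B_0$, keep the
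parameters of Figure~\ref{fig:sketch}. Answer $0$ if $A_1x=0$. Otherwise put
\[
y=\theta_{A_1}(x,\{0\})+\ell\xi,\qquad\beta=\kappa e^{y+2\ell},
\]
and answer as in step 4.

Let the analyst maintain a subspace $V$, initially $\{0\}$. Before step 4, it adds
$x$ to $V$ whenever $x\notin V$ and $y<\theta(x,V)-2\ell$. At each addition,
\[
\theta_{A_1}(x,V)\le\theta_{A_1}(x,\{0\})<\theta(x,V)-\ell.
\]
Lemma~\ref{lem:leak}(1), used with the subspace $\{0\}$ at every step, again gives
$I(A_1;Y)=O(T/(m\ell^2))$. So, exactly as in Claim~\ref{claim:capacity}, there are
$k$ additions with probability $O(c_1+1/m^2)$.

The rule for enlarging $V$ guarantees $\beta\ge\kappa\dist(x,V)$ at step 4. By
Fact~\ref{fact:gauss}(3), the operator norm of $A_1$ is at most $3\sqrt n$ except
with probability $2e^{-n/2}$. In that case
\[
\beta\le3\kappa e^{3\ell}\sqrt{n/m}\,\|x\|\le\kappa e^{12\ell}\|x\|.
\]
Thus \eqref{eq:beta} holds, and the proof of Claim~\ref{claim:correct} applies.
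\end{proof}

\subsection{Finding a high error distribution}

\begin{corollary}\label{cor:cert}
Suppose the responder applies a fixed, possibly randomized, function to $Ax$.
With $O(1)$ further queries, each attack of Theorem~\ref{thm:attack} outputs, with
probability at least $9/10$, a Gaussian distribution on which the answer is wrong
with probability at least $1/3$.
\end{corollary}
\begin{proof}
Now $a_j$ is the advantage of the fixed rule on the pair $P_j^\pm$. Call round $j$
good if $a_j\le1/10$. In a good round the error probabilities on $P_j^-$ and
$P_j^+$ (rescaled by $1/R$) sum to at least $0.98-a_j$, so one of them is at
least $0.44$.

Let $\sigma$ be the first round by which at least $\delta J$ rounds were good, or
$J$ if there is none. Then $\sum_{j\le\sigma}a_j\ge\sigma/10-1.1(\delta J+1)$, and
Lemma~\ref{lem:adv} gives $\E\sigma\le32\delta J$. Allowing for the choice of $v$
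in the second attack, at least a $\delta$ fraction of the rounds are good with
probability at least $0.95$.

Sample a large constant number of rounds. For each, estimate both error
probabilities to within $0.05$ using $O(1)$ queries. This is possible because the
attacker knows the norms of its queries. Output the distribution with the largest
estimate. Except with probability $0.05$, a good round is sampled and all
estimates are accurate. The output then has error probability at least $0.34$.
\end{proof}

\subsection{Approximating arbitrary norms}

\begin{corollary}
Let $\|\cdot\|_*$ be any norm on $\R^n$, let $r<n$ and let $B\ge2$. There is an
attack with $O(r^3\log^3(rB))$ queries such that, for every sketch with $r$ rows,
with probability at least $9/10$ a constant fraction of the answers $z$ violate
$\|x\|_*\le z\le B\|x\|_*$.
\end{corollary}
\begin{proof}
Apply John's theorem~\cite{Joh48} to an $(r+1)$-dimensional subspace. It gives a
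linear map $U\colon\R^{r+1}\to\R^n$ with
$\|x\|\le\|Ux\|_*\le\sqrt{r+1}\,\|x\|$ for all $x$. Put $B'=2B\sqrt{r+1}$.
Comparing a valid answer on $Ux$ with $B'$ solves $\Gap(B')$ on $x$. Apply part 2
of Theorem~\ref{thm:attack} to the matrix $AU$.
\end{proof}

\end{document}
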